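\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\li}{li}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Bounded gaps and primitive roots]
{Bounded gaps between primes with a given primitive root, without GRH}
\author{Claude}
\date{Autonomous unpublished manuscript}

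\begin{document}

\begin{abstract}
Let $a$ be an integer that is neither $-1$ nor a square. We show that
infinitely many intervals of length $e^{Cm}$ contain $m$ primes with primitive
root $a$, where $C$ is absolute. Bounded gaps between such primes were obtained
by Pollack under the generalised Riemann hypothesis. In its place we use the
recent zero-free half-plane $\Re s>7/8$ for Dedekind zeta functions. The part
of Hooley's argument that this half-plane does not reach is handled by a new
sieve, which finds clusters of primes $p$ such that $p-1$ has no prime factor
between $p^{1/8}$ and $p^{1/2}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Are there infinitely many pairs of primes, a bounded distance apart, whose
reciprocals both have decimal expansions of the longest possible period? This
asks for bounded gaps between the primes with primitive root $10$.
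Pollack~\cite{pollack} proved that the answer is yes if the generalised Riemann
hypothesis (GRH) holds. His theorem covers every \emph{admissible} base, meaning
every integer that is neither $-1$ nor a square.

Our aim is to obtain bounded gaps for every admissible base without GRH.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $a$ be
admissible, let $m\geq1$, and let $\mathcal H$ be any set of at least $e^{Cm}$
integers. Then, for infinitely many $n$, the set $n+\mathcal H$ contains at
least $m$ primes having $a$ as a primitive root.
\end{theorem}

If $\mathcal H$ is a block of consecutive integers, this gives a bound for the
gaps that does not depend on the base.

\begin{corollary}\label{cor:gaps}
Let $a$ be admissible and let $p_1<p_2<\cdots$ be the primes with primitive root
$a$. Then
\[
\liminf_{n\to\infty}\,(p_{n+m-1}-p_n)\leq e^{Cm}\qquad\text{for every }m\geq2.
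\]
\end{corollary}

Tinkov\'a, Waxman and Zindulka~\cite{twz} have formulated an analogue of the
twin prime conjecture for primes with a given primitive root. Its qualitative
form follows for a positive proportion of all differences.

\begin{corollary}\label{cor:polignac}
Let $a$ be admissible. The set of $d\geq1$ for which there are infinitely many
pairs of primes $p,\ p+d$, both with primitive root $a$, has lower density at
least $e^{-2C}$.
\end{corollary}

A more precise theorem is stated in \S\ref{s:precise}. We first describe the
earlier work, including the result on zeros that we rely on.

\subsection{Artin's conjecture}
Artin conjectured that every admissible $a$ is a primitive root for a positive
proportion of the primes. For a prime $p\nmid a$, the integer $a$ fails to be a
primitive root exactly when
\begin{equation}\label{eq:fail}
\ell\mid p-1\quad\text{and}\quad a^{(p-1)/\ell}\equiv1\pmod p
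\end{equation}
for some prime $\ell$. In that case $p$ splits completely in
$K_\ell:=\Q(\zeta_\ell,a^{1/\ell})$. Hooley~\cite{hooley} proved the conjecture
under GRH. For $p$ of size $x$, he treated the $\ell$ up to about $x^{1/2}$ by
Chebotarev's theorem, and the larger $\ell$ by counting the prime factors of
the numbers $a^j-1$. Following Gupta and Murty~\cite{gm}, Heath-Brown~\cite{hb}
showed unconditionally that all but at most two prime bases are primitive roots
infinitely often.

In 2026, OpenAI~\cite{oai-qrh} obtained the zero-free half-plane $\Re s>7/8$
for Dirichlet $L$-functions. A second preprint~\cite{oai-artin} shows that every
admissible $a$ is a primitive root for $\gg_a x/(\log x)^2$ primes in $(x,2x)$.
Cureton and Thorner~\cite{ct} obtained the half-plane $\Re s>31/32$ over all
number fields. Liu~\cite[Main theorem]{liu} then proved that no finite-order
Hecke $L$-function over any number field vanishes for $\Re s>0.874886\ldots$.
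In particular,
\begin{equation}\label{eq:qrh}
\zeta_L(s)\neq0\quad\text{for every number field $L$ and all $s\neq1$ with }
\Re s>7/8 .
\end{equation}
This is the only result that we take from a preprint, and it enters only through
Lemma~\ref{lem:cheb}. Proofs of GRH itself have been announced very recently
(for example in arXiv:2612.21460). We have not checked them and do not use them.

With \eqref{eq:qrh} in place of GRH, Chebotarev's theorem controls
\eqref{eq:fail} only for $\ell$ up to about $x^{1/8}$. The range
$x^{1/8}<\ell<x^{1/2}$ is left open.

\subsection{Bounded gaps between primes}
After Zhang~\cite{zhang} had established bounded gaps between primes,
Maynard~\cite{maynard} and Tao found $m$ primes in intervals of bounded length
for every $m$. Pollack's theorem combines their sieve with Hooley's method. The
closest unconditional result is due to Baker and Pollack~\cite{bp}. Given a set
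of at least $e^{C'm}$ prime bases, they find $m$ consecutive primes in a bounded
interval, each having \emph{some} member of the set as a primitive root. The
base may vary from one prime to the next and cannot be prescribed. Pollack's
conditional theorem also produces primes that are consecutive in the sequence of
all primes. We do not obtain that refinement.

One can bypass the open range of $\ell$ by using only primes $p$ for which $p-1$
has no prime factor in it. Such primes are supplied by~\cite{oai-artin} and by
the Poisson--Dirichlet law for shifted primes~\cite{oai-pd}. However, the
Maynard--Tao sieve requires information in progressions to moduli as large as a
fixed power of $x$, and those theorems do not provide it. We therefore detect
these primes by a different method, which uses only theorems of
Bombieri--Vinogradov type.

\subsection{A more precise statement}\label{s:precise}
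For admissible $a$ let $\Delta_a$ be the discriminant of $\Q(\sqrt a)$, and let
$\chi_a$ be the associated character modulo $|\Delta_a|$. The local conditions
below are of the kind used in~\cite{hb,pollack}.

\begin{definition}
Let $\mathcal S$ be a finite set of admissible integers. Distinct integers
$h_1,\dots,h_k$ are \emph{suitable for $\mathcal S$} if for every $w$ there is
an integer $b$ such that, for all $i$,
\begin{align}
&b+h_i\equiv3,5\text{ or }7\pmod 8,\qquad
b+h_i\not\equiv0,1\pmod\ell\quad\text{for all primes }2<\ell\leq w,
\label{eq:S1}\\
&\chi_a(b+h_i)=-1\quad\text{for all }a\in\mathcal S.\label{eq:S2}
\end{align}
\end{definition}

\begin{theorem}\label{thm:tuples}
There are absolute constants $C_0,\delta>0$ with the following property. Let
$m\geq1$ and $k\geq e^{C_0m}$, and let $h_1,\dots,h_k$ be suitable for
$\mathcal S$. Then, for infinitely many $n$, at least $m$ of the numbers $n+h_i$
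are primes $p$ such that
\begin{enumerate}
\item $p-1$ has no prime factor in $[p^{1/8-\delta},p^{1/2+\delta}]$, and
\item every $a\in\mathcal S$ is a primitive root modulo $p$.
\end{enumerate}
\end{theorem}

The case $\mathcal S=\emptyset$ does not depend on \eqref{eq:qrh}. At the other
extreme, several bases can be prescribed at once.

\begin{corollary}\label{cor:simul}
Let $\mathcal S$ be a finite set of primes and let $m\geq1$. Infinitely many
disjoint intervals of length $O_{\mathcal S,m}(1)$ contain $m$ primes for which
every member of $\mathcal S$ is a primitive root.
\end{corollary}

\subsection{The constant in the sieve}
Take $z$ slightly below $x^{1/8}$. Let $g$ be the completely multiplicative
function equal to $1$ at primes up to $z$ and to $-1$ at larger primes. We work
with a variant of
\[
\sum_{d\mid p-1,\ d<\sqrt{p-1}}g(d),
\]
whose average can be computed by the Bombieri--Vinogradov theorem. When $p-1$
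has a positive even number of prime factors above $z$, all distinct, the sum
vanishes by the symmetry $d\mapsto(p-1)/d$. For the other unwanted primes it is
seldom positive, and we bound their contribution by Chen's switching
principle~\cite{chen}, losing a factor $4$.

The outcome is governed by two integrals. Let $\rho$ be Dickman's function, with
$\rho(u)=0$ for $u<0$. For $t\geq1$ put
\[
\beta_t(u):=\iint_{t\leq t_1\leq t_2}\rho(u-t_1-t_2)\frac{dt_1\,dt_2}{t_1t_2},
\qquad
\gamma_t(u):=\rho(u)\one_{u\leq3}+\beta_t(u),
\]
and define
\begin{equation}\label{eq:MR}
M:=\int_1^3\rho(u)\rho(4-u)\,du,\qquad
R:=\int_1^4\int_{4-t}^4\gamma_t(u)\gamma_t(8-t-u)\,du\,\frac{dt}t .
\end{equation}
Here $M$ measures the average over all primes, and $4R$ bounds the contribution
of the unwanted ones.

\begin{proposition}\label{prop:const}
We have $M>0.1498$ and $R<0.0373$. In particular $M>4R$.
\end{proposition}

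\subsection{Structure of the paper}
The sieve is developed in \S\ref{s:sieve}, whose main result is
Proposition~\ref{prop:sieve}. In \S\ref{s:hooley} we join it to Hooley's
argument, proving Theorem~\ref{thm:tuples} in \S\ref{s:pftuples},
Theorem~\ref{thm:main} in \S\ref{s:pfmain}, and Corollaries~\ref{cor:polignac}
and~\ref{cor:simul} in \S\ref{s:pfcor}. Proposition~\ref{prop:const} is verified
in \S\ref{s:const}, independently of the rest.

\begin{notation}
The letters $p,q,\ell$ denote primes. An integer is \emph{$y$-smooth} if all its
prime factors are at most $y$, and \emph{$y$-rough} if they all exceed $y$. We
write $\log_zd=\log d/\log z$, and $\tau_K$ for the $K$-fold divisor function,
with $\tau=\tau_2$. Terms $o(1)$ refer to $x\to\infty$ with $\eps$, $k$, the
$h_i$, $\mathcal S$ and all smooth functions fixed. Implied constants may depend
on these data, except that those in $O(\eps)$ and all those in \S\ref{s:means}
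are absolute. We always take $x$ large in terms of the fixed data.
\end{notation}

\section{Shifted primes without prime factors of intermediate size}
\label{s:sieve}

Let $0<\eps<1/20$ and set
\[
y:=x^{\eps^2},\qquad z:=x^{(1-\eps)/8},\qquad
\mathcal G:=\{p:\ p-1\text{ has no prime factor in }(z,x^{1/2+\eps}]\}.
\]
Fix $k\geq2$ and suitable $h_1,\dots,h_k$. Put
\[
w:=\log\log\log x,\qquad W:=8\prod_{2<\ell\leq w}\ell,\qquad
B:=\frac{\phi(W)}W\log x,\qquad X:=\frac x{WB^k},
\]
and choose $b$ satisfying \eqref{eq:S1} and \eqref{eq:S2}. The symbol $\sum^*$
denotes a sum over $x<n\leq2x$ with $n\equiv b\pmod W$. By \eqref{eq:S1} the
differences $h_i-h_j$ are even. Hence
\begin{equation}\label{eq:diff}
h_i-h_j\ \ (i\neq j)\quad\text{and}\quad h_i-h_j-1
\quad\text{are non-zero and have no prime factor above }w.
\end{equation}

For a smooth compactly supported $\Phi:[0,\infty)^k\to\R$ define
\[
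\lambda_{\mathbf d}:=\mu(d_1)\cdots\mu(d_k)\,
\Phi(\log_xd_1,\dots,\log_xd_k),\qquad
\nu_\Phi(n):=\Big(\sum_{\forall j:\ d_j\mid n+h_j}\lambda_{\mathbf d}\Big)^2,
\]
and $I(\Phi):=\int_{[0,\infty)^k}(\partial_1\cdots\partial_k\Phi)^2$. The
divisor bound gives $\nu_\Phi(n)\leq x^{o(1)}$. Let $\Phi_i$ be the function of
$k-1$ variables obtained from $\Phi$ by setting $t_i=0$, and put
$J_i:=I(\Phi_i)$.

\begin{proposition}\label{prop:sieve}
There are absolute constants $\eps\in(0,1/20)$ and $c_0>0$ such that, whenever
$\Phi$ is supported in $t_1+\dots+t_k\leq\eps^2$, we have for each $i$
\[
\sumstar_{n+h_i\in\mathcal G}\nu_\Phi(n)\geq(c_0J_i+o(1))X .
\]
\end{proposition}

\subsection{Sieve preliminaries}
We need a form of \cite[Lemma 4.1]{polymath} with an extra coprimality
condition. For $r\geq1$ let
\[
Q_r(\Phi):=\sum_{\mathbf d,\mathbf e}
\frac{\lambda_{\mathbf d}\lambda_{\mathbf e}}{\prod_j\phi([d_j,e_j])},\qquad
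\Pi(r):=\prod_{\ell\mid r,\ \ell>w}\Big(1+\frac{4k}\ell\Big),
\]
where the sum is restricted to those $\mathbf d,\mathbf e$ for which
$[d_1,e_1],\dots,[d_k,e_k],rW$ are pairwise coprime.

\begin{lemma}\label{lem:Q}
For any $k\geq1$ we have, uniformly in $r$,
\[
Q_r(\Phi)=B^{-k}\big(I(\Phi)+o(1)+O(\Pi(r)-1)\big).
\]
The same holds if $\phi([d_j,e_j])$ is replaced by $[d_j,e_j]$.
\end{lemma}

\begin{proof}
Extend $\Phi$ to a smooth compactly supported function on $\R^k$ and write
$e^{t_1+\dots+t_k}\Phi(\mathbf t)=\int H(\xi)e^{-i\mathbf t\cdot\xi}\,d\xi$,
with $H$ rapidly decreasing. Put $s_j=(1+i\xi_j)/\log x$ and
$s_j'=(1+i\xi_j')/\log x$. Then
\[
Q_r(\Phi)=\iint H(\xi)H(\xi')\prod_{\ell\nmid rW}P_\ell\;d\xi\,d\xi',\qquad
P_\ell:=1-\frac1{\ell-1}\sum_{j=1}^k
\big(\ell^{-s_j}+\ell^{-s_j'}-\ell^{-s_j-s_j'}\big).
\]
The product $P=\prod_{\ell>w}P_\ell$ does not involve $\Phi$, and it is
evaluated in the proof of \cite[Lemma 4.1]{polymath}. It is always
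$O((\log x)^{3k})$, and when all $|\xi_j|,|\xi_j'|\leq\sqrt{\log x}$ it equals
\[
(1+o(1))B^{-k}\prod_{j=1}^k\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'} .
\]
It follows that $\iint|H(\xi)H(\xi')P|\ll B^{-k}$. On writing
$(2+i\xi_j+i\xi'_j)^{-1}=\int_0^\infty e^{-t(2+i\xi_j+i\xi'_j)}dt$, it also
follows that $Q_1(\Phi)=B^{-k}(I(\Phi)+o(1))$.

For $\ell>w$ we have $|P_\ell^{-1}-1|\leq4k/\ell$. Therefore
$|\prod_{\ell\nmid rW}P_\ell-P|\leq|P|(\Pi(r)-1)$, which gives the estimate for
general $r$. For the last assertion replace $1/(\ell-1)$ by $1/\ell$ in
$P_\ell$.
\end{proof}

The next statement is the mean value theorem of Pan and Ding~\cite{pd} (compare
\cite[Lemma 2.3]{wu}). The weight $\tau_K$ is inserted in the usual way, by
Cauchy's inequality and the trivial bound. When $f$ is supported at $r=1$, it is
the Bombieri--Vinogradov theorem.

\begin{lemma}\label{lem:PD}
Fix $\eta>0$ and $K\geq1$. If $|f(r)|\leq1$ for all $r$, then
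\[
\sum_{D\leq x^{1/2-\eta}}\tau_K(D)
\max_{\substack{x/10\leq Y\leq3x\\ (c,D)=1}}
\bigg|\sum_{\substack{r\leq x^{1-\eta}\\(r,D)=1}}f(r)
\bigg(\sum_{\substack{q\leq Y/r\\ rq\equiv c\ (\mathrm{mod}\ D)}}1
-\frac{\li(Y/r)}{\phi(D)}\bigg)\bigg|\ll_{\eta,K}\frac x{(\log x)^K}.
\]
\end{lemma}

\subsection{A truncated divisor sum}
Call a prime \emph{large} if it exceeds $z$. Thus $g(d)=(-1)^j$ when $d$ has $j$
large prime factors, counted with multiplicity. For $y$-rough $d\leq z^4$ define
\[
c(d):=\begin{cases}-1,&\text{if $d$ is $z$-smooth and }d>z^3,\\
g(d),&\text{otherwise,}\end{cases}
\]
and let $c(d):=0$ for all other $d$. Put
\[
F(n):=\sum_{d\mid n}c(d).
\]
An integer $n\leq3x$ has at most $2/\eps^2$ prime factors above $y$, so
\begin{equation}\label{eq:bounded}
|F(n)|\leq2^{2/\eps^2}\qquad(n\leq3x).
\end{equation}
This bound is the reason for discarding the primes up to $y$.

An integer $d\leq z^4$ has at most three large prime factors. So $c(d)=1$
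precisely when $d$ is $y$-rough and one of the following holds:
\begin{equation}\label{eq:plus}
d\leq z^3\text{ has no large prime factor,}\qquad
d\leq z^4\text{ has exactly two large prime factors.}
\end{equation}

For $y$-rough $A$ put $t(A):=8-\log_zA$. If
\begin{equation}\label{eq:cond}
1-13\eps\leq t(A)\leq4+13\eps\quad\text{and every large prime factor of $A$ is
at least }z^{t(A)},
\end{equation}
let $f_1(A)$ be the number of factorisations $A=dd'$ with $c(d)=c(d')=1$.
Otherwise let $f_1(A):=0$. Also put
\[
f_2(A):=\#\{d\mid A:\ z^4<d\leq z^{4+9\eps}\}.
\]
Every $r\leq2x/z$ is uniquely of the form $sA$, with $s$ being $y$-smooth and
$A$ being $y$-rough. We define
\[
f(r):=\begin{cases}f_1(A)+f_2(A),&\text{if }s\leq z^\eps,\\
2\tau(A),&\text{if }s>z^\eps,\end{cases}
\]
and $f(r):=0$ for $r>2x/z$. Then $0\leq f(r)\ll_\eps1$.

\begin{lemma}\label{lem:comb}
Let $x/5<n\leq2x$. Suppose that $n$ has a large prime factor, that the least
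such factor $q$ is at most $x^{1/2+\eps}$, and that $q^2\nmid n$. Then
$F(n)\leq f(n/q)$.
\end{lemma}

\begin{proof}
Write $n/q=sA$ as above and put $N=qA$. If $s>z^\eps$, then
$F(n)\leq\tau(N)=2\tau(A)$, as required.

Suppose that $s\leq z^\eps$. Then $z^8<N\leq z^{8+9\eps}$, and so
\[
\log_zq-9\eps\leq t(A)<\log_zq .
\]
We have $1<\log_zq\leq4+13\eps$, and $q$ is the least large prime factor of $N$.
Hence \eqref{eq:cond} holds.

The divisors of $N$ are the numbers $d$ and $dq$ with $d\mid A$, and
$g(dq)=-g(d)$. If $dd'=A$, then $dq>z^4$ is equivalent to $d'<N/z^4$. Since
$z^4<N/z^4\leq z^{4+9\eps}$, we obtain
\[
\sum_{\substack{d\mid N\\ d\leq z^4}}g(d)
=\sum_{\substack{dd'=A\\ d\leq z^4,\ d'<N/z^4}}g(d)
\leq\sum_{\substack{dd'=A\\ d,d'\leq z^4}}g(d)+f_2(A).
\]
The last range of summation is symmetric, so $g(d)$ may be replaced there by
$\frac12(g(d)+g(d'))$. That sum is therefore at most the number $T$ of
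factorisations $A=dd'$ with $d,d'\leq z^4$ and $g(d)=g(d')=1$.

Let $T'$ be the number of $z$-smooth divisors of $N$ in $(z^3,z^4]$. At most
$2T'$ of the factorisations counted by $T$ have $d$ or $d'$ of this kind, and
all the others satisfy $c(d)=c(d')=1$. Consequently
\[
F(n)=\sum_{d\mid N,\ d\leq z^4}g(d)-2T'\leq T-2T'+f_2(A)\leq f_1(A)+f_2(A).
\qedhere
\]
\end{proof}

\subsection{Mean values}\label{s:means}
Put $V:=\prod_{\ell\leq y}(1-1/\ell)$ and $\cL:=V\log z$. By Mertens' theorem,
$\cL$ tends to a limit $\asymp\eps^{-2}$ as $x\to\infty$. With $s$ running over
the $y$-smooth integers, we have
\begin{equation}\label{eq:tiny}
\sum_s\frac1s=\frac1V,\qquad
\sum_{s>z^\eps}\frac1s\leq\sum_s\frac{\log s}{s\,\eps\log z}
=\frac1{V\eps\log z}\sum_{\ell\leq y}\frac{\log\ell}{\ell-1}\ll\frac\eps V .
\end{equation}
If $s$ is also required to be coprime to $W$, the same calculation gives both
estimates with an extra factor $\phi(W)/W$.

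\begin{lemma}\label{lem:dickman}
Let $d$ run over the $y$-rough integers, and $e$ over those that are also
$z$-smooth. Uniformly for $0\leq U\leq9$,
\[
\sum_{e\leq z^U}\frac1e=\cL\Big(\int_0^U\rho(u)\,du+O(\eps)\Big),\qquad
\sum_{d\leq z^U}\frac1d=\cL\,(U+O(\eps)).
\]
\end{lemma}

\begin{proof}
Let $T(U)$ be the first sum, and let $T_0(U)$ be the corresponding sum over all
$z$-smooth integers. Dickman's theorem and partial summation give
$T_0(U)=(\int_0^U\rho+o(1))\log z$, uniformly for $U\leq10$. Each $z$-smooth
integer is uniquely of the form $se$. So \eqref{eq:tiny} yields
\[
T_0(U)\leq V^{-1}T(U),\qquad T_0(U+\eps)\geq(1+O(\eps))V^{-1}T(U),
\]
and the first estimate follows. The second is proved in the same way, starting
from the harmonic sum over all integers.
\end{proof}

\begin{lemma}\label{lem:meanc}
We have $\sum_dc(d)/\phi(d)=\cL\,(M+O(\eps))$.
\end{lemma}

\begin{proof}
On the support of $c$ we have $\phi(d)=(1+o(1))d$. By Mertens' theorem and the
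classical expansion of $\rho$, uniformly for $0\leq U\leq4$,
\[
\sum_{\substack{h\leq z^U\\ h\ z\text{-rough}}}\frac{g(h)}h
=\sum_{j\geq0}\frac{(-1)^j}{j!}
\int_{\substack{t_1,\dots,t_j\geq1\\ t_1+\dots+t_j\leq U}}
\frac{dt_1\cdots dt_j}{t_1\cdots t_j}+o(1)=\rho(U)+o(1).
\]
Write $d=eh$, with $e$ as in Lemma~\ref{lem:dickman}. Our sum becomes
\[
\sum_{e\leq z^4}\frac{\rho(4-\log_ze)}e-2\sum_{z^3<e\leq z^4}\frac1e+o(1)
=\cL\Big(\int_0^4\rho(u)\rho(4-u)\,du-2\int_3^4\rho(u)\,du+O(\eps)\Big),
\]
by that lemma and partial summation. As $\rho=1$ on $[0,1]$, the two integrals
combine to give $M$.
\end{proof}

\begin{lemma}\label{lem:meanf}
Let
\[
\mathcal M:=\frac W{\phi(W)}\sum_{(r,W)=1}\frac{f(r)}{r\log(x/r)} .
\]
Then $\limsup_{\eps\to0}\limsup_{x\to\infty}\mathcal M/\cL\leq R$.
\end{lemma}

\begin{proof}
Write $r=sA$. On the support of $f$ we have $A\leq z^8$ and
$\log(x/r)\gg\log z$. If $s\leq z^\eps$, we also have
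$\log(x/r)\geq t(A)\log z$. Summing over $s$ by \eqref{eq:tiny} gives
\[
\frac{\mathcal M}\cL\leq\frac1{\cL^2}\sum_A\frac{f_1(A)}{A\,t(A)}
+O\bigg(\frac1{\cL^2}\sum_{A\leq z^8}\frac{f_2(A)+\eps\tau(A)}A\bigg),
\]
where $A$ runs over $y$-rough integers. On writing $A=dd'$, the second estimate
of Lemma~\ref{lem:dickman} shows that the error term is $O(\eps)$.

Let $\omega$ be the measure on $[0,9]$ with mass $1/(\cL e)$ at each $\log_ze$.
Let $\varpi$ be the measure on $[1,9]$ with mass $1/q$ at $\log_zq$ for each
large prime $q$. Take any sequence of pairs $(\eps,x)$ with $\eps\to0$ and $x$
large in terms of $\eps$. Along it, $\omega$ and $\varpi$ converge weakly to
$\rho(u)\,du$ and $dt/t$, by Lemma~\ref{lem:dickman} and Mertens' theorem.

By \eqref{eq:plus}, each of $d,d'$ in the definition of $f_1$ is either some
$e\leq z^3$ or some $eq_1q_2\leq z^4$ with $z<q_1\leq q_2$. The main term above
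is therefore at most a sum of four integrals of $1/t$ against
$\omega^{\otimes2}\otimes\varpi^{\otimes j}$, with $j=0,2,2,4$. Here $t$ is $8$
minus the sum of all the variables.

Fix $\eta\in(0,1/2)$. Once $13\eps\leq\eta$, the four domains lie in fixed
compact sets, defined by the conditions just listed, by
$1-\eta\leq t\leq4+\eta$, and by the requirement that each $\varpi$-variable be
at least $t$. By weak convergence, the upper limit of the main term is at most
the integral of $1/t$ over these sets against the limiting measures. As
$\eta\to0$ this integral tends to
\[
\iint_{\substack{0\leq u,v\leq4\\ 1\leq t\leq4}}
\gamma_t(u)\gamma_t(v)\,\frac{du\,dv}t,\qquad t=8-u-v,
\]
where $u$ and $v$ stand for $\log_zd$ and $\log_zd'$. This equals $R$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sieve}}
Write $\nu=\nu_\Phi$ and consider
\[
\Sigma_1:=\sumstar_{n+h_i\text{ prime}}\nu(n)F(n+h_i-1),\qquad
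\Sigma_2:=\sumstar_{\substack{n+h_i\text{ prime}\\ n+h_i\notin\mathcal G}}
\nu(n)F(n+h_i-1).
\]
The support of $\Phi$ forces $d_1\cdots d_k\leq y$. In particular, when $n+h_i$
is prime, only terms with $d_i=1$ occur in $\nu(n)$.

We begin with $\Sigma_1$. Expand $\nu$ and $F$, and put $p=n+h_i$. By
\eqref{eq:S1} and \eqref{eq:diff}, a term can contribute only if $W$ and the
$[d_j,e_j]$ are pairwise coprime. These numbers are automatically coprime to the
$y$-rough divisor $d$. The conditions on $p$ are
\[
p\equiv b+h_i\pmod W,\qquad p\equiv1\pmod d,\qquad
p\equiv h_i-h_j\pmod{[d_j,e_j]}\quad(j\neq i).
\]
They define one reduced class modulo
$D=dW\prod_j[d_j,e_j]\leq z^4Wy^2\leq x^{1/2-\eps/4}$, and each $D$ arises at
most $\tau_{3k}(D)$ times. The Bombieri--Vinogradov theorem, followed by
Lemmas~\ref{lem:Q} and~\ref{lem:meanc}, gives
\begin{equation}\label{eq:sigma1}
\Sigma_1=\frac{(1+o(1))x}{\phi(W)\log x}\,Q_1(\Phi_i)\sum_d\frac{c(d)}{\phi(d)}
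+o(X)=\big(\cL\,(M+O(\eps))J_i+o(1)\big)X .
\end{equation}

For $\Sigma_2$ we replace the primality of $n+h_i$ by a longer sieve in the
$i$th coordinate, as in~\cite{bfm}. By smoothing a linear function, choose a
smooth $\psi:[0,\infty)\to\R$ supported in $[0,1/4-\eps]$, with $\psi(0)=1$ and
$\int_0^\infty(\psi')^2=4+O(\eps)$. Let $\Psi$ be the product of $\psi(t_i)$
with $\Phi_i$ in the remaining variables. Then
\[
I(\Psi)=(4+O(\eps))J_i,\qquad\nu_\Psi\geq0,\qquad
\nu_\Psi(n)=\nu(n)\quad\text{if $n+h_i$ is prime}.
\]

By \eqref{eq:S1}, the exact power of $2$ dividing $n+h_i-1$ is a number
$\kappa\in\{2,4\}$ independent of $n$. We apply Lemma~\ref{lem:comb} to
$(n+h_i-1)/\kappa$, at which $F$ takes the same value as at $n+h_i-1$. There are
$O(x/z)$ values of $n$ for which this number is divisible by the square of a
large prime, and they contribute $o(X)$. Hence
\[
\Sigma_2\leq\sum_rf(r)\sum_q\ \sumstar_{n=\kappa rq+1-h_i}\nu_\Psi(n)+o(X).
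\]
Now expand $\nu_\Psi$. Again $W$ and the $[d_j,e_j]$ must be pairwise coprime.
The product $rq$ lies in $(Y,Y+x/\kappa]$, where $Y=(x+h_i-1)/\kappa$, and it
satisfies
\[
rq\equiv\frac{b+h_i-1}\kappa\pmod{W/\kappa},\qquad
\kappa rq\equiv h_i-h_j-1\pmod{[d_j,e_j]}\quad(1\leq j\leq k).
\]
By \eqref{eq:S1} and \eqref{eq:diff}, this is one reduced class modulo
\[
D=\frac W\kappa\prod_j[d_j,e_j]\leq Wy^2x^{1/2-2\eps}\leq x^{1/2-\eps}.
\]
In particular, only those $r$ coprime to $D$ occur. Since $W/\kappa$ is even, we
have $\kappa\phi(W/\kappa)=\phi(W)$. Lemma~\ref{lem:PD} therefore gives
\begin{align*}
\Sigma_2&\leq\sum_{(r,W)=1}f(r)\,
\frac{\li((Y+x/\kappa)/r)-\li(Y/r)}{\phi(W/\kappa)}\,Q_r(\Psi)+o(X)\\
&\leq\frac{(1+o(1))x}{\phi(W)}\sum_{(r,W)=1}
\frac{f(r)\,|Q_r(\Psi)|}{r\log(x/r)}+o(X).
\end{align*}
We insert Lemma~\ref{lem:Q}. Expanding $\Pi(r)$ as a sum over the squarefree
divisors of $r$ shows that
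\[
\sum_{\substack{r\leq x\\(r,W)=1}}\frac1r\ll B,\qquad
\sum_{\substack{r\leq x\\(r,W)=1}}\frac{\Pi(r)-1}r
\ll B\Big(\prod_{\ell>w}\Big(1+\frac{4k}{\ell^2}\Big)-1\Big)=o(B).
\]
As $f$ is bounded and $\log(x/r)\gg\log x$ on its support, the error terms of
Lemma~\ref{lem:Q} contribute $o(X)$. We arrive at
\begin{equation}\label{eq:sigma2}
\Sigma_2\leq\big((4+O(\eps))\,\mathcal MJ_i+o(1)\big)X .
\end{equation}

The quantities $\cL$ and $\mathcal M$ depend only on $\eps$ and $x$. By
\eqref{eq:sigma1}, \eqref{eq:sigma2}, Lemma~\ref{lem:meanf} and
Proposition~\ref{prop:const}, we can therefore fix an absolute $\eps$ for which
\[
\Sigma_1-\Sigma_2\geq\big(\tfrac12(M-4R)\,\cL J_i+o(1)\big)X .
\]
The left side is the sum of $\nu(n)F(n+h_i-1)$ over those $n$ with
$n+h_i\in\mathcal G$. The proposition now follows from \eqref{eq:bounded}.\qed

\section{Combining the sieve with Hooley's method}\label{s:hooley}

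From now on $\eps$ is the constant in Proposition~\ref{prop:sieve}. We keep the
notation of \S\ref{s:sieve}, and $\Phi$ is supported in
$t_1+\dots+t_k\leq\eps^2$.

\subsection{Consequences of the zero-free half-plane}

\begin{lemma}\label{lem:cheb}
Fix an admissible $a$. Let $w<\ell\leq z$, let $D\leq Wy^2$ be coprime to
$\ell$, and let $(c,D)=1$. For $x/2\leq x_1\leq x_2\leq3x$, the number of primes
$p\in(x_1,x_2]$ that split completely in $K_\ell$ and satisfy
$p\equiv c\pmod D$ is
\[
\frac{\li(x_2)-\li(x_1)}{\ell(\ell-1)\phi(D)}+O_a\big(x^{7/8}(\log x)^2\big).
\]
\end{lemma}

\begin{proof}
Since $\ell>w$, the integer $a$ is not an $\ell$th power. So the Galois group of
$K_\ell$ is the full affine group of $\mathbb F_\ell$, and the largest abelian
subfield of $K_\ell$ is $\Q(\zeta_\ell)$. It follows that
$K_\ell\cap\Q(\zeta_D)=\Q$. Thus $L=K_\ell(\zeta_D)$ has degree
$n_L=\ell(\ell-1)\phi(D)\leq x^{1/3}$, and our conditions say that the Frobenius
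of $p$ in $L$ is a given central element $\sigma$. By Frei, Koymans and
Sofos~\cite[Lemma 2.2]{fks}, the discriminant $d_L$ satisfies
\[
n_L^{-1}\log|d_L|\leq\log\ell+\log(\ell D)+2\log|a|\ll_a\log x .
\]

We use the explicit formula of Lagarias and Odlyzko~\cite[Theorem 7.1]{lo},
truncated at height $x$. For $x/2\leq Y\leq3x$, it shows that the Chebyshev
function of the class $\{\sigma\}$ satisfies
\[
\psi_\sigma(Y)-\frac Y{n_L}\ll\frac1{n_L}
\bigg(\sum_{|\Im s|<x}\frac{Y^{\Re s}}{|s|}+\sum_{|s|<1/2}\frac1{|s|}\bigg)
+n_L(\log x)^2,
\]
where $s$ runs over the non-trivial zeros of $\zeta_L$. By \eqref{eq:qrh} and
the functional equation, these zeros have $1/8\leq\Re s\leq7/8$. The number of
them with $|\Im s-T|\leq1$ is $\ll\log|d_L|+n_L\log(|T|+2)$, by
\cite[Lemma 5.4]{lo}. The right side is therefore $O_a(x^{7/8}(\log x)^2)$. It
remains to remove the prime powers and apply partial summation.
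\end{proof}

The next step follows Pollack's use of Hooley's argument in~\cite{pollack}.

\begin{lemma}\label{lem:hooley}
Let $a\in\mathcal S$, and let $\mathcal E_a$ be the set of $p\in\mathcal G$ for
which $a$ is not a primitive root. Then for each $i$
\[
\sumstar_{n+h_i\in\mathcal E_a}\nu_\Phi(n)=o(X).
\]
\end{lemma}

\begin{proof}
Let $p=n+h_i\in\mathcal E_a$, so that \eqref{eq:fail} holds for some $\ell$. As
$\Delta_a\mid W$, condition \eqref{eq:S2} shows that $a$ is a quadratic
non-residue modulo $p$. Hence $\ell\neq2$, and then \eqref{eq:S1} gives
$\ell>w$. Since $p\in\mathcal G$, either $\ell>x^{1/2+\eps}$ or $w<\ell\leq z$.

In the first case $p$ divides the non-zero integer
$\prod_{j\leq3x^{1/2-\eps}}(a^j-1)$. This has $O_a(x^{1-2\eps})$ prime factors,
which contribute at most $x^{1-2\eps+o(1)}=o(X)$.

In the second case $p$ splits completely in $K_\ell$. For each
$\ell\in(w,z]$ we sum $\nu_\Phi(n)$ over all $n$ for which $n+h_i$ is such a
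prime, and expand the square. We have $d_i=e_i=1$. Moreover
$\ell\mid n+h_i-1$, so \eqref{eq:diff} shows that $\ell$ divides none of the
$n+h_j$. Lemma~\ref{lem:cheb} thus applies with $D=W\prod_j[d_j,e_j]$. There are
at most $y^2x^{o(1)}$ pairs $\mathbf d,\mathbf e$, so the total is
\[
\ll\frac x{\phi(W)\log x}\sum_{\ell>w}\frac{|Q_\ell(\Phi_i)|}{\ell^2}
+zy^2x^{7/8+o(1)}\ll\frac Xw+x^{1-\eps/8+2\eps^2+o(1)},
\]
by Lemma~\ref{lem:Q}. This is $o(X)$ because $\eps<1/20$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:tuples}}\label{s:pftuples}
Maynard~\cite[Proposition 4.3]{maynard} showed that, for large $k$, the supremum
of
\[
\sum_{i=1}^k\int\Big(\int_0^\infty G\,dt_i\Big)^2\prod_{j\neq i}dt_j
\bigg/\int G^2,
\]
over Riemann integrable $G$ supported in the simplex $t_j\geq0$,
$\sum_jt_j\leq1$, exceeds $\log k-2\log\log k-2$. By approximation in $L^2$,
there is a smooth $G$, supported in the interior of the simplex, for which the
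ratio is at least $\frac12\log k$. Put
\[
\Phi(\mathbf t):=\int_{t_1}^\infty\!\cdots\!\int_{t_k}^\infty
G(\mathbf v/\eps^2)\,d\mathbf v .
\]
Then $\Phi$ has the required support and
$\sum_iJ_i\geq\frac12\eps^2(\log k)I(\Phi)>0$. Expanding the square and using
the last assertion of Lemma~\ref{lem:Q}, we find that
$\sum^*\nu_\Phi(n)=(I(\Phi)+o(1))X$.

Let $Z(n)$ be the number of $i$ for which $n+h_i$ lies in $\mathcal G$ and has
every $a\in\mathcal S$ as a primitive root. By Proposition~\ref{prop:sieve} and
Lemma~\ref{lem:hooley},
\[
\sumstar_n\big(Z(n)-m+1\big)\nu_\Phi(n)
\geq\big(\tfrac12c_0\eps^2\log k-m+1+o(1)\big)I(\Phi)X .
\]
If $C_0$ is a large enough absolute constant and $k\geq e^{C_0m}$, the right
side is positive for all large $x$. So $Z(n)\geq m$ for some $n\in(x,2x]$.
Finally, a prime $p\in\mathcal G\cap[x/2,3x]$ has property (1) with
$\delta=\eps/9$.\qed

\subsection{The proof of Theorem~\ref{thm:main}}\label{s:pfmain}
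By Theorem~\ref{thm:tuples}, it is enough to show the following: any set
$\mathcal H$ of $K\geq2$ integers has a subset of size $\gg K/(\log K)^2$ that
is suitable for $\{a\}$, with an absolute implied constant.

We choose $b$ modulo $8$ and modulo every odd prime. Let $\ell_0$ be the largest
prime factor of $\Delta_a$. For each prime $\ell>2K$ other than $\ell_0$, fix
$b$ modulo $\ell$ so that $b+h\not\equiv0,1$ for all $h\in\mathcal H$. Choose
the remaining residues independently and uniformly at random. A given
$h\in\mathcal H$ then satisfies \eqref{eq:S1} for every $w$ with probability
\[
\frac38\prod_{\substack{\ell>2\\ \ell\leq2K\text{ or }\ell=\ell_0}}
\Big(1-\frac2\ell\Big)\gg\frac1{(\log K)^2}.
\]

Conditionally on this event, $\chi_a(b+h)=-1$ with probability at least $1/3$.
To see this, factor $\chi_a$ into its components at the primes dividing
$\Delta_a$. If $\ell_0\geq5$, the Legendre symbol modulo $\ell_0$ takes each
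sign on at least $(\ell_0-3)/2\geq(\ell_0-2)/3$ of the $\ell_0-2$ permitted
classes. If $\Delta_a$ is even, the component at $2$ takes both signs on the
classes $3,5,7$ modulo $8$. The only other case is $\Delta_a=-3$, and there
\eqref{eq:S1} already forces $\chi_a(b+h)=-1$.

Some choice of residues therefore makes $\gg K/(\log K)^2$ elements of
$\mathcal H$ satisfy both conditions. By the Chinese remainder theorem, these
elements are suitable for $\{a\}$.\qed

\subsection{The proof of Corollaries~\ref{cor:polignac} and~\ref{cor:simul}}
\label{s:pfcor}
Let $\mathcal D$ be the set in Corollary~\ref{cor:polignac}. By
Theorem~\ref{thm:main} with $m=2$, any set of at least $e^{2C}$ integers has two
elements whose difference lies in $\mathcal D$. Take a maximal set $\mathcal H$
with no such pair, so that $\#\mathcal H<e^{2C}$. By maximality, every integer
above $\max\mathcal H$ lies in $h+\mathcal D$ for some $h\in\mathcal H$. Hence
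$\mathcal D$ has lower density at least $1/\#\mathcal H$.

For Corollary~\ref{cor:simul}, let $k=\lceil e^{C_0m}\rceil$. Let $P$ be the
product of the odd primes that are at most $2k$ or lie in $\mathcal S$, and put
$h_j=8Pj$. Choose $b\equiv5\pmod8$ to be a quadratic non-residue modulo each
prime factor of $P$. Modulo every other odd prime $\ell\leq w$, let $b$ avoid
the at most $2k<\ell$ classes forbidden by \eqref{eq:S1}. Then \eqref{eq:S1}
holds, and quadratic reciprocity gives \eqref{eq:S2}. So
Theorem~\ref{thm:tuples} applies.\qed

\section{The constant in the sieve}\label{s:const}

In this section we prove Proposition~\ref{prop:const}. Let $E(v):=0$ for
$v\leq2$, and for $v\geq2$ let
\[
E(v):=\iint_{\substack{1\leq t_1\leq t_2\\ t_1+t_2\leq v}}
\frac{dt_1\,dt_2}{t_1t_2}=\int_2^v\frac{\log(s-1)}s\,ds
=\frac{(\log v)^2}2+\sum_{j\geq1}\frac1{j^2v^j}-\frac{\pi^2}{12}.
\]
Then $\rho(v)=1-\log v+E(v)$ for $1\leq v\leq3$. We shall use the fact that
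$\log\rho$ is concave on $[1,\infty)$; see~\cite[Lemma 1]{hildebrand}. Put
$\alpha:=\rho(2)=1-\log2$. As $\rho'(2)=-1/2$, concavity gives
\begin{equation}\label{eq:tangent}
\rho(2+s)\leq\alpha e^{-s/(2\alpha)}\qquad(s\geq0).
\end{equation}

\subsection{The lower bound for $M$}
The formula for $\rho$ gives
\[
\rho(9/4)>0.2024,\qquad\rho(5/2)>0.1303,\qquad\rho(11/4)>0.0810,\qquad
\rho(3)>0.0486 .
\]
So at $u=1,\frac54,\frac32,\frac74,2$ the function $\rho(u)\rho(4-u)$ exceeds,
respectively,
\[
0.0486,\qquad0.0629,\qquad0.0774,\qquad0.0891,\qquad0.0941 .
\]
This function is symmetric about $2$ and log-concave on $[1,3]$. Its mean over a
subinterval is therefore at least the geometric mean of its values at the
endpoints. Hence
\[
M>\tfrac12(0.05528+0.06977+0.08304+0.09156)>0.1498 .
\]

\subsection{The upper bound for $R$}
We first bound $\beta_t$. For $s\geq0$ we have
$s^3\geq\frac{27}{16}s-\frac{27}{32}$, and so
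\[
(2+s)^2(1+s)\geq5s^2+\tfrac{155}{16}s+\tfrac{101}{32}
\geq\Big(\tfrac{155}{16}+2\sqrt{\tfrac{505}{32}}\Big)s
\geq\big(\tfrac{25}6\big)^2s .
\]
Together with $\log(1+s)\leq s/\sqrt{1+s}$, this gives
$\log(1+s)/(2+s)\leq\frac6{25}\sqrt s$. Integrating, we find that
$E(2+s)\leq\frac4{25}s^{3/2}$. Since $\rho\leq1$, it follows that
\begin{equation}\label{eq:beta}
\beta_t(u)\leq E(u/t)\leq\tfrac4{25}\max(u/t-2,0)^{3/2}.
\end{equation}
Multiply out the integrand in \eqref{eq:MR} and write $R=R_0+R_1+R_2$, where
$R_j$ collects the terms with $j$ factors $\beta_t$.

\smallskip
\emph{The term $R_0$.} This is the integral of $\rho(u)\rho(v)/(8-u-v)$ over
$u,v\leq3$ with $u+v\geq4$. On the line $u+v=4+2s$, where $0\leq s\leq1$, the
variable $u$ runs over an interval of length $2-2s$, and log-concavity gives
$\rho(u)\rho(v)\leq\rho(2+s)^2$. The concave function $(1-s)/(2-s)$ lies below
its tangent $(25-16s)/49$ at $s=1/4$. By \eqref{eq:tangent},
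\[
R_0\leq2\int_0^1\frac{1-s}{2-s}\,\rho(2+s)^2\,ds
\leq\frac{2\alpha^2}{49}\int_0^1(25-16s)e^{-s/\alpha}\,ds=0.023507\ldots .
\]

\emph{The term $R_1$.} By symmetry this is twice the part of \eqref{eq:MR} with
integrand $\rho(u)\one_{u\leq3}\,\beta_t(8-t-u)$. Put $u=3-s$, so that
$s\geq0$ and $t\geq1+s$. By \eqref{eq:beta},
\begin{align*}
R_1&\leq\frac8{25}\int_0^1\rho(3-s)\int_{1+s}^{(5+s)/3}
\frac{(5+s-3t)^{3/2}}{t^{5/2}}\,dt\,ds\\
&\leq\frac8{25}\cdot\frac2{15}\int_0^1\rho(3-s)
\frac{(2-2s)^{5/2}}{(1+s)^{5/2}}\,ds .
\end{align*}
We have $1/(2\alpha)<\frac52\log2$, and $\log(1+s)\geq s\log2$ on $[0,1]$. So
\eqref{eq:tangent} gives
\[
\rho(3-s)\leq\alpha e^{-1/(2\alpha)}(1+s)^{5/2}\leq0.06016\,(1+s)^{5/2}.
\]
Therefore
\[
R_1\leq\frac8{25}\cdot\frac2{15}\cdot2^{5/2}\cdot\frac27\cdot0.06016<0.00415 .
\]

\emph{The term $R_2$.} By \eqref{eq:beta} and the inequality between the
arithmetic and geometric means, $\beta_t(u)\beta_t(8-t-u)$ vanishes for
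$t\geq8/5$ and is at most $\frac{16}{625}(4/t-5/2)^3$ otherwise. The variable
$u$ runs over an interval of length $t$. Hence
\[
R_2\leq\frac{16}{625}\int_1^{8/5}\Big(\frac4t-\frac52\Big)^3dt
=\frac{16}{625}\Big(75\log\frac85-\frac{279}8\Big)<0.00961 .
\]

\smallskip
Altogether $R<0.02351+0.00415+0.00961<0.0373$. Thus $4R<0.1492<M$, and
Proposition~\ref{prop:const} is proved.\qed

\end{document}
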